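\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}

\title[Positivity of holographic relative entropy]{Area-minimizing hypersurfaces and positivity of holographic relative entropy in asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21, secondary 53A10, 53C24}

\begin{document}
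\begin{abstract}
We prove the time-symmetric case of the positive energy theorems for boundary balls predicted by Lashkari, Lin, Ooguri, Stoica and Van Raamsdonk, in every dimension $n+1\ge3$. In an asymptotically hyperbolic manifold with scalar curvature at least $-n(n+1)$, the renormalized area of an area-minimizing hypersurface spanning the boundary of a round ball at infinity is at most the modular energy of the ball. The difference is nondecreasing in the ball, and it vanishes only if the enclosed region is a hyperbolic half-space (cf.\ Theorem \ref{thm:main}). The proof uses a density estimate which keeps the singularities of these hypersurfaces in a compact set (cf.\ Theorem \ref{thm:structure}).
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Area-minimizing hypersurfaces and relative entropy in AH manifolds}

In \cite{HSY}, He, Shi and Yu constructed area-minimizing hypersurfaces asymptotic to parallel hyperplanes in asymptotically flat manifolds of any dimension. They used a density estimate to keep the singularities away from infinity, and then used the hypersurfaces to detect the mass. We transfer this idea to asymptotically hyperbolic (AH) manifolds and apply it to a problem from holography.

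Let $(M^{n+1},g)$, $n\ge2$, be an AH manifold with conformal infinity $S^n$ and mass aspect function $\mu$; see Definition \ref{def:AH}. Let $b=dr^2+\sinh^2r\,g_0$ be the hyperbolic metric, and put $M_\lambda=M\setminus\{r\ge\lambda\}$. A \emph{ball} is a set
\[
B=\{\theta\in S^n:\theta\cdot\theta_0>\cos\alpha\},\qquad \theta_0\in S^n,\quad 0<\alpha<\pi .
\]
We write $P_B$ for the totally geodesic hypersurface of $\mathbf H^{n+1}$ that spans $\partial B$. A \emph{minimizing region} for $B$ is a subset of $M$ that locally minimizes perimeter and is asymptotic to $B$; see Definition \ref{def:min}.

\begin{theorem}\label{thm:structure}
Let $(M^{n+1},g)$ be an AH manifold, $n\ge2$.
\begin{enumerate}
\item Every ball $B$ has a minimizing region.
\item There is a compact set $\mathbf K$, locally uniform in $B$, outside of which the boundary of each minimizing region for $B$ is the normal graph over $P_B$ of a smooth function $u$ with $|u|+|\nabla u|+|\nabla^2u|\le Ce^{-(n-\frac14)r}$. In particular the singular set lies in $\mathbf K$.
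\item The renormalized area
\[
A(B)=\lim_{\lambda\to\infty}\big(|\partial\Omega\cap M_\lambda|_g-|P_B\cap\{r<\lambda\}|_b\big)
\]
exists, is the same for all minimizing regions $\Omega$ for $B$, and is a locally Lipschitz function of $B$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm:structure} is preparatory. In hyperbolic space, existence and regularity at infinity go back to Anderson \cite{And} and Hardt--Lin \cite{HL}. Renormalized area was introduced by Graham--Witten \cite{GW}, and its first variation was studied by Alexakis--Mazzeo \cite{AM}.
\end{remark}

Define the \emph{modular energy} and the \emph{relative entropy} of $B$ by
\[
E(B)=\int_B\frac{\theta\cdot\theta_0-\cos\alpha}{\sin\alpha}\,\mu,\qquad \mathcal S(B)=E(B)-A(B).
\]
In the AdS/CFT correspondence, $(M,g)$ is a moment of time symmetry of a spacetime that describes a quantum state. Up to a common positive factor, $A(B)$ is the entanglement entropy of $B$ in excess of the vacuum value \cite{RT}, and $E(B)$ is the excess of the modular Hamiltonian \cite{CHM}. Thus $\mathcal S(B)$ is the relative entropy of the state and the vacuum on $B$ \cite{BCHM}.

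Quantum relative entropy is nonnegative and increases with the region. From this, Lashkari, Lin, Ooguri, Stoica and Van Raamsdonk \cite{LLOSV} predicted an infinite family of positive energy theorems in general relativity, one for each ball. Their argument assumes that a dual quantum theory exists. It leaves open the geometric problem of deriving these inequalities from an energy condition, which in the time-symmetric case reads $R_g\ge-n(n+1)$. The earlier results known to us concern perturbations of the vacuum to first or second order \cite{BCHM,LMOS,LV}, or highly symmetric metrics \cite{LRSV}. Our main theorem solves the time-symmetric problem.

\begin{theorem}\label{thm:main}
Let $(M^{n+1},g)$, $n\ge2$, be an AH manifold with $R_g\ge-n(n+1)$.
\begin{enumerate}
\item If $B\subset B'$ are balls, then $\mathcal S(B)\le\mathcal S(B')$.
\item For every ball $B$ we have $\mathcal S(B)\ge0$, that is,
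\[
A(B)\le\int_B\frac{\theta\cdot\theta_0-\cos\alpha}{\sin\alpha}\,\mu .
\]
\item If $\mathcal S(B)=0$, then $B$ has a minimizing region which is isometric to a hyperbolic half-space.
\end{enumerate}
\end{theorem}

\begin{remark}\
\begin{itemize}
\item No smallness or symmetry is assumed, and $\mu$ may change sign. The minimizing hypersurfaces may be singular, disconnected or non-unique, and they may jump as $B$ varies.
\item The proof uses the hyperbolic positive mass theorem (PMT), stated as Theorem \ref{thm:PMT}. If $M$ is spin, only the published spinorial version \cite{Wang,CH} is needed. Otherwise we rely on the preprints listed after Theorem \ref{thm:PMT}.
\item We do not treat data that are not time-symmetric, where extremal surfaces of codimension two replace the minimizers.
\end{itemize}
\end{remark}

It is natural to compare Theorem \ref{thm:main} with Penrose inequalities, such as the recent ones in \cite{BZ,OAI}. Those bound the area of a compact horizon by the total mass. Here the hypersurface is noncompact, and only the mass aspect inside $B$ enters. Thus Theorem \ref{thm:main} is a localized, effective form of the PMT. For example, if $E(B)<0$, then the hypersurface spanning $\partial B$ must have an area deficit of at least $|E(B)|$.

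\subsection{Outline of Proofs}
For Theorem \ref{thm:structure} we follow the scheme of \cite{HSY}. We solve Plateau problems in an exhaustion and trap the solutions with barriers. A comparison shows that the density is close to one outside a compact set, and Allard's theorem gives smoothness there.

The new observation behind Theorem \ref{thm:main} is the following. Enlarge $B$ by a hyperbolic translation. Then $E$ changes at the rate of a mass integral over $B$, while $A$ changes at most at the rate of a flux along $\partial B$. The difference of the two rates is \emph{the mass of the minimizing region itself}, regarded as an AH half-space with minimal boundary. Monotonicity thus becomes a positive mass statement, and positivity follows by shrinking $B$ to a point.

For smooth spin half-spaces, a PMT was proved by Almaraz and de Lima \cite{AdL}. Our regions can be singular and need not be spin, so we prove the statement we need directly. Since the singular set is compact, we can smooth the boundary, as in Gromov \cite{Gro}, without changing it near infinity. We then cut off, correct conformally and double, as in \cite{ABdL}. The equality case uses a variational argument in the spirit of \cite{HJM}.

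\subsection{Organization of The Paper}
Section 2 contains the definitions, the estimates for minimizing regions and the proof of Theorem \ref{thm:structure}. Theorem \ref{thm:main} is proved in Section 3.

\section{Proof of Theorem \ref{thm:structure}}

We first fix the class of manifolds. The asymptotics are those of \cite{Wang}, that is, the Fefferman--Graham form.

\begin{definition}\label{def:AH}
A connected, orientable, metrically complete smooth Riemannian manifold $(M^{n+1},g)$ is \emph{asymptotically hyperbolic} if the following hold. The boundary $\partial M$ is compact, possibly empty, and has positive outward mean curvature. The complement of a compact set is identified with $\{r>r_*\}\subset\mathbf H^{n+1}$, and there $g=b+q$ with $q(\partial_r,\cdot)=0$ and
\[
q=(\sinh r)^{1-n}\kappa+q',\qquad \sum_{k\le4}|\nabla^kq'|_b=o(e^{-(n+1)r}),
\]
where $\kappa$ is a smooth symmetric $2$-tensor on $S^n$. The \emph{mass aspect} is $\mu=\frac{n+1}2\tr_{g_0}\kappa$.
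\end{definition}

Manifolds with several AH ends, such as two-sided black holes, are included: cut off all ends but one along large spheres. We use the following notation.
\begin{itemize}
\item $N=n+1$ and $a=n-\frac14$. Thus $n-1<a<n$ and $2a>N$. Also $S_\lambda=\{r=\lambda\}$.
\item For a ball $B$ let
\[
V=V_B=\frac{\theta\cdot\theta_0\sinh r-\cos\alpha\cosh r}{\sin\alpha},\qquad \Pi=\Pi_B=\{V>0\},\qquad P=P_B=\{V=0\}.
\]
In Fermi coordinates $(s,y)\in\mathbf R\times P$ we have $b=ds^2+\cosh^2s\,\gamma$ and $V=\sinh s$.
\item A \emph{weight} for $B$ is a function $W=\cosh\dist_b(o,\cdot)$ with $o\in P$. It satisfies $W=\cosh s\cdot W|_P$, and $\Delta_\gamma W=nW$ on $P$. With respect to $b$,
\begin{equation}\label{eq:VW}
\begin{gathered}
\nabla^2V=Vb,\qquad \nabla^2W=Wb,\\
|\nabla V|^2=V^2+1,\qquad |\nabla W|^2=W^2-1,\qquad\langle\nabla V,\nabla W\rangle=VW .
\end{gathered}
\end{equation}
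The limits of $V/\cosh r$ and $W/\cosh r$ on $S^n$ are denoted by $v_B$ and $w$. So $E(B)=\int_Bv_B\mu$.
\item Given $B$ and $W$, put
\begin{equation}\label{eq:path}
V_t=V\cosh t+W\sinh t,\qquad W_t=V\sinh t+W\cosh t,\qquad X=V\nabla W-W\nabla V .
\end{equation}
Then $V_t=V_{B_t}$ for a strictly increasing family of balls $B_t$, and $W_t$ is a weight for $B_t$. The Killing field $X$ generates the translations that carry $\Pi_B$ to $\Pi_{B_t}$. Any two balls with $\overline B\subset B'$ lie on such a path; take $o$ on the common perpendicular of $P_B$ and $P_{B'}$.
\item Mean curvature is taken with respect to the outward normal $\nu$, so small balls have $H>0$.
\item Constants depend on $g$ and are uniform for $(B,o)$ in a compact set.
\end{itemize}

We construct minimizers in Section 2.1, estimate their density in Section 2.2, and study their renormalized area in Section 2.3.

\subsection{Plateau problem and barriers}

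For later use we allow a small prescribed mean curvature. Fix a smooth function $h>0$ on $M$ with $h=e^{-Nr}$ near infinity. All sets below have locally finite perimeter and avoid a neighborhood of $\partial M$.

\begin{definition}\label{def:min}
Let $\eta\ge0$. A set $\Omega$ is an \emph{$\eta$-minimizing region} for $B$ if
\begin{enumerate}
\item it minimizes $\Per(\Omega)-\eta\int_\Omega h$ with respect to compactly supported changes;
\item in $M\cup S^n$, it contains the part in $M$ of a neighborhood of each point of $B$, and it misses a neighborhood of each point of $S^n\setminus\overline B$.
\end{enumerate}
For $\eta=0$ we call $\Omega$ a \emph{minimizing region}.
\end{definition}

We use the standard theory of such sets \cite{Giu,Sim,Mag}. We may take $\Omega$ open, with $\Sigma=\partial\Omega$ the support of its perimeter measure. Off a closed set of dimension at most $n-7$, $\Sigma$ is smooth and has $H=\eta h$. A point of $\Sigma$ touched by a ball contained in $\Omega$ is regular, because a minimizing cone in a half-space is a hyperplane. Perimeters are locally uniformly bounded. Sequences of minimizers subconverge in $L^1_{loc}$ to minimizers, with local Hausdorff convergence of the boundaries.

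In a collar of $\partial M$, the outward unit normal $\xi$ of the equidistant hypersurfaces has $\Div\xi>0$. Fix $\eta_0\in(0,1]$ with $\Div\xi>\eta_0h$ there. From now on $0\le\eta\le\eta_0$. No constant in this section depends on $\eta$ or $\Omega$.

\begin{lemma}\label{lem:barrier}
There is $\Lambda$ such that $\{|V|W^a>\Lambda\}$ lies in the end of $M$, and on this set the $g$-unit gradient $\xi$ of $|V|W^a$ satisfies $\Div_g\xi>h$.
\end{lemma}

\begin{proof}
We may assume $V>0$. Put $\psi=\log V+a\log W$, $Y=\nabla V/V$ and $Z=\nabla W/W$. By \eqref{eq:VW},
\[
\nabla^2\psi=(1+a)b-Y\otimes Y-aZ\otimes Z,\qquad 1\le|\nabla\psi|\le C(1+V^{-1}).
\]
On a level set of $\psi$ the tangential parts satisfy $Y^\top=-aZ^\top$, and $|Z|\le1$. So the tangential Hessian is bounded, and its trace is at least $(1+a)(n-a)>0$. Hence the level sets have bounded second fundamental form and $b$-mean curvature at least $c\min\{1,V\}$. Where $VW^a\ge1$, this is at least $c'e^{-ar}$. Passing from $b$ to $g$ changes the mean curvature by $O(e^{-Nr})$. Finally, $r$ is large on $\{VW^a>\Lambda\}$ when $\Lambda$ is large.
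\end{proof}

\begin{proposition}\label{prop:exist}
Every ball has an $\eta$-minimizing region. Each such region $\Omega$ misses the collar of $\partial M$ and satisfies
\begin{equation}\label{eq:trap}
\{VW^a>\Lambda\}\subset\Omega,\qquad\Omega\cap\{VW^a<-\Lambda\}=\emptyset .
\end{equation}
\end{proposition}

\begin{proof}
Let $U$ be the part of one of the foliated barrier regions that lies beyond a generic leaf. If $\Omega\cap U$ is bounded, the divergence theorem gives
\[
\Per(\Omega)-\Per(\Omega\setminus U)\ge\int_{\Omega\cap U}\Div\xi ,
\]
where the perimeters are computed in a large bounded set. So removing $\Omega\cap U$ strictly lowers the functional, unless this set is null. In the same way, if $U\setminus\Omega$ is bounded and not null, adding it strictly lowers the functional.

Let $\Omega$ be $\eta$-minimizing for $B$. It follows that $\Omega$ misses the collar. For $t>0$ the set $\Omega\cap\{V_tW_t^a<-\Lambda\}$ is bounded, since $\overline B\subset B_t$; hence it is empty. For $t<0$ we get $\{V_tW_t^a>\Lambda\}\subset\Omega$ likewise. Letting $t\to0$ gives \eqref{eq:trap}.

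For existence, minimize the functional among sets that equal $\Pi$ outside $M_\lambda$ and miss the half of the collar adjacent to $\partial M$. By the first paragraph, the solutions satisfy \eqref{eq:trap} and miss the whole collar, and the constraint near $\partial M$ plays no role. A subsequential limit as $\lambda\to\infty$ is $\eta$-minimizing, and it is asymptotic to $B$ by \eqref{eq:trap}.
\end{proof}

\subsection{Density estimate and regularity near infinity}

Write $\mathcal B_\rho(x)$ for geodesic balls of $g$, and $\omega_n$ for the volume of the unit ball in $\mathbf R^n$.

\begin{proposition}\label{prop:density}
For each $\delta>0$ there are $\rho\in(0,\delta)$ and $r_\delta$ such that every $\eta$-minimizing region for $B$ satisfies
\[
|\Sigma\cap\mathcal B_\rho(x)|\le(1+\delta)\,\omega_n\rho^n\qquad\text{for all $x\in\Sigma$ with $r(x)\ge r_\delta$.}
\]
\end{proposition}

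\begin{proof}
By \eqref{eq:trap}, in $\mathcal B_1(x)$ the sets $\Omega$ and $\Pi$ differ only within the slab $|s|\le Ce^{-ar(x)}$. Replace $\Omega$ by $\Pi$ inside $\mathcal B_\rho(x)$. Minimality bounds $|\Sigma\cap\mathcal B_\rho(x)|$ by the sum of $|P\cap\mathcal B_\rho(x)|$, the area of $\partial\mathcal B_\rho(x)$ within the slab, and the integral of $h$ over $\mathcal B_\rho(x)$. For fixed $\rho$, the last two terms tend to zero as $r(x)\to\infty$. The first tends to the area of a disk of radius $\rho$ in $\mathbf H^n$, which is $(1+O(\rho^2))\omega_n\rho^n$. Choose $\rho$ first and then $r_\delta$.
\end{proof}

Call $\Omega$ \emph{admissible} for $B$ if, outside a compact set, it equals $\{s>u(y)\}$ for some $u\in C^2(P)$ with
\begin{equation}\label{eq:decay}
|u|+|\nabla u|+|\nabla^2u|\le Ce^{-ar}.
\end{equation}
Consider such a graph in any metric of the form $b+O(e^{-Nr})$, where the error is measured in $C^1$. Since $2a>N$, its induced metric and mean curvature are
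\begin{equation}\label{eq:graph}
\gamma+O(e^{-Nr})\qquad\text{and}\qquad H=\Delta_\gamma u-nu+O(e^{-Nr}).
\end{equation}

\begin{corollary}\label{cor:graph}
There is $r_0$ such that every $\eta$-minimizing region for $B$ equals $\{s>u(y)\}$ outside $M_{r_0}$. Here $u$ is smooth, satisfies \eqref{eq:decay} with a uniform constant, and $|\Delta_\gamma u-nu|\le Ce^{-Nr}$.
\end{corollary}

\begin{proof}
The geometry of $g$ and the generalized mean curvature of $\Sigma$ are uniformly bounded. So Proposition \ref{prop:density} and Allard's theorem \cite{All} apply. There is a fixed $\rho'>0$ such that $\Sigma\cap\mathcal B_{\rho'}(x)$ is a single graph with bounded $C^{1,1/2}$ norm whenever $r(x)$ is large. This graph lies in a slab whose width tends to zero, so it is a graph over $P$ with small slope. By \eqref{eq:trap}, each normal segment across the slab meets $\Sigma$. The local graphs therefore form one graph $s=u(y)$, with $|u|\le Ce^{-ar}$. Schauder estimates for the equation $H=\eta h$ give \eqref{eq:decay}, and \eqref{eq:graph} gives the last bound.
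\end{proof}

Let $\vartheta$ be the outward conormal of $P\cap S_\lambda$ in $P$. We have $|P\cap S_\lambda|\le Ce^{(n-1)\lambda}$ and $|W(\Delta_\gamma u-nu)|\le Ce^{-nr}$. By Green's formula, there is a number $\mathcal F(\Omega,W)$, the \emph{flux} of $\Omega$, such that
\begin{equation}\label{eq:flux}
\Big|\mathcal F(\Omega,W)-\int_{P\cap S_\lambda}(W\partial_\vartheta u-u\,\partial_\vartheta W)\Big|\le Ce^{-\lambda}.
\end{equation}
In particular, the flux is continuous along convergent sequences of $\eta$-minimizing regions for $B$.

\subsection{Renormalized area and its variation}

For admissible $\Omega$ put
\[
\mathcal A(\Omega)=\lim_{\lambda\to\infty}\big(\Per(\Omega;M_\lambda)-|P\cap\{r<\lambda\}|_b\big).
\]
The limit exists. Indeed, the area element of the graph is $1+O(e^{-Nr})$, and this error is integrable on $P$. Moreover, cutting the graph along $S_\lambda$ instead of over $P\cap S_\lambda$ changes its area by $O(e^{(n-1-a)\lambda})=o(1)$. For the same reasons, the limit is unchanged if the spheres $S_\lambda$ are given another center.

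\begin{lemma}\label{lem:least}
An admissible set is a minimizing region for $B$ if and only if it has the least value of $\mathcal A$ among the admissible sets for $B$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a minimizing region and let $\Omega'$ be admissible. Interpolate between their graph functions over $\{\lambda\le r\le\lambda+1\}$. This gives a competitor equal to $\Omega'$ inside and to $\Omega$ outside. By \eqref{eq:graph}, the areas of all three graphs over this annulus agree up to $O(e^{-2\lambda})$. Letting $\lambda\to\infty$ gives $\mathcal A(\Omega)\le\mathcal A(\Omega')$. The converse holds because compact changes preserve admissibility.
\end{proof}

So $A(B)$ is well defined and equals this least value.

\begin{lemma}\label{lem:variation}
The function $A$ is locally Lipschitz. If $\Omega$ is a minimizing region for $B$ and $B_t$ is given by \eqref{eq:path}, then
\[
A(B_t)\le A(B)-t\,\mathcal F(\Omega,W)+o(t)\qquad\text{as }t\to0 .
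\]
\end{lemma}

\begin{proof}
Let $X$ be any Killing field of $b$. Multiply it by a cutoff function that vanishes on $M_{r_0}$ and equals $1$ near infinity, and let $\Phi_t$ be the flow of the resulting field $\tilde X$. Near infinity $\Phi_t$ is an isometry of $b$. So $\Phi_t(\Omega)$ is admissible for the ball $\Phi_t(B)$, and
\[
\mathcal A(\Phi_t\Omega)-\mathcal A(\Omega)=\int_\Sigma(J_t-1),
\]
where $J_t$ is the $g$-Jacobian of $\Phi_t|_\Sigma$. Since $|X|+|\nabla X|\le Ce^r$, we have $|\mathcal L_Xg|=|\mathcal L_Xq|\le Ce^{-nr}$. Thus $|\partial_tJ_t|\le Ce^{-nr}$ for small $t$, and this bound is integrable on $\Sigma$. Hence $A(\Phi_tB)\le A(B)+C|t|$. The isometry group is transitive on balls and $C$ is locally uniform, so $A$ is locally Lipschitz.

By dominated convergence, $t\mapsto\mathcal A(\Phi_t\Omega)$ has derivative $\int_\Sigma\Div_\Sigma\tilde X$ at $t=0$. As $\Sigma$ is stationary, this is the limit of the flux of $X$ through the curves, or spheres, of $\Sigma$ lying over $P\cap S_\lambda$. For $X$ as in \eqref{eq:path},
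\[
X=-W|_P\,\partial_s+\tanh s\,\nabla^\gamma(W|_P).
\]
So the one-form $g(X,\cdot)$ restricts on the graph to $-W\,du+u\,dW+O(e^{-nr})$. By \eqref{eq:graph} and \eqref{eq:flux}, the limit is $-\mathcal F(\Omega,W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Part (1) is Proposition \ref{prop:exist}, part (2) is Corollary \ref{cor:graph}, and part (3) follows from Lemmas \ref{lem:least} and \ref{lem:variation}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

From now on $R_g\ge-nN$. For a minimizing region $\Omega$ for $B$ and a weight $W$, define the \emph{mass of $\Omega$} by
\[
m(\Omega,W)=\int_Bw\mu+\mathcal F(\Omega,W).
\]
Along the path \eqref{eq:path} we have $E(B_t)=\int_{S^n}(v_B\cosh t+w\sinh t)_+\,\mu$, whose derivative at $t=0$ is $\int_Bw\mu$. So Lemma \ref{lem:variation} gives
\begin{equation}\label{eq:key}
\mathcal S(B_t)\ge\mathcal S(B)+t\,m(\Omega,W)+o(t).
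\end{equation}
Our main task is to find a minimizing region with $m\ge0$.

\subsection{Doubling and smoothing}

Put $c_n=\frac{4n}{n-1}$ and $p=\frac{n+3}{n-1}$. Let $\tilde G=(1+\phi)^{4/(n-1)}G$ with $\phi>-1$. The conformal change formulas and the inequality $(1+\phi)^p\ge1+p\phi$ give
\begin{equation}\label{eq:conformal}
\begin{aligned}
(1+\phi)^p(R_{\tilde G}+nN)&\ge c_n(-\Delta_G+N)\phi+(R_G+nN)(1+\phi),\\
2(1+\phi)^{\frac{n+1}{n-1}}H_{\tilde G}&=c_n\partial_\nu\phi+2H_G(1+\phi).
\end{aligned}
\end{equation}
The first line is an equality up to $O(\phi^2)$. We need the following special case of the hyperbolic PMT. In it, $\rho=\dist_b(o,\cdot)$ and $W=\cosh\rho$.

\begin{theorem}\label{thm:PMT}
Let $(Y^{N},G)$ be complete, connected, orientable and without boundary, with $R_G\ge-nN$. Suppose that outside a compact set it is the exterior of a ball in $\mathbf H^N$, with $G=(1+\phi)^{4/(n-1)}b$. Suppose that $\phi$ and its derivatives are $O(e^{-N\rho})$, and that $R_G+nN=O(e^{-2N\rho})$. Then
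\[
\lim_{\lambda\to\infty}c_n\int_{\{\rho=\lambda\}}(\phi\,\partial_\rho W-W\partial_\rho\phi)\ge0 .
\]
\end{theorem}

The limit is a positive multiple of the energy. For spin manifolds the theorem is due to Wang \cite{Wang} and Chru\'sciel--Herzlich \cite{CH}. In general, Chru\'sciel--Delay \cite{CD}, building on \cite{ACG}, reduce it to the asymptotically flat spacetime PMT. The latter is proved in \cite{EHLS} for $N\le7$. For all dimensions see \cite{BW,HKLZ}.

The next lemma adapts the corner smoothing of Miao \cite{Miao}; see also \cite{BQ}.

\begin{lemma}\label{lem:double}
Let $(D^N,G)$ be complete, connected and orientable, with smooth boundary, $R_G\ge-nN$ and $H_G\ge0$. Suppose that outside a compact set $D$ is the half-space $\overline\Pi$, with $G=(1+\phi)^{4/(n-1)}b$. Suppose that $o\in P$, and that the even extension of $\phi$ across $P$ is smooth and satisfies the decay conditions of Theorem \ref{thm:PMT}. Then
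\[
\mathfrak M:=\lim_{\lambda\to\infty}c_n\int_{\{\rho=\lambda\}\cap\Pi}(\phi\,\partial_\rho W-W\partial_\rho\phi)\ge0 .
\]
\end{lemma}

\begin{proof}
Let $Y$ be the double of $D$; it is spin if $D$ is. In Fermi coordinates along $\partial D$ the doubled metric is $dt^2+\gamma_{|t|}$. It is smooth away from a compact set $\Gamma\subset\partial D$. Take $\zeta\in C_c^\infty(\partial D)$ with $0\le\zeta\le1$ and $\zeta=1$ near $\Gamma$. Take a smooth, even, convex function $\sigma$ with $\sigma(t)=|t|$ for $|t|\ge\delta$ and $\sigma''\le C/\delta$. Define
\[
G_\delta=dt^2+\zeta\gamma_{\sigma(t)}+(1-\zeta)\gamma_{|t|}.
\]
This metric is smooth. It converges uniformly to $G$ as $\delta\to0$, and differs from $G$ only in a compact layer of volume $O(\delta)$. In the layer, where $\zeta=1$,
\[
R_{G_\delta}=-\sigma''\tr_{\gamma_\sigma}\gamma'_\sigma+O(1)=2\sigma''\,(H_G+O(\delta))+O(1)\ge-C .
\]
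Where $\zeta\ne1$ we have $\gamma_0'=0$, so $\gamma_\sigma-\gamma_{|t|}$ is bounded in $C^2$ and $R_{G_\delta}\ge-C$ again.

Choose smooth functions $0\le f_\delta\le C$ with $R_{G_\delta}+nN\ge-f_\delta$, supported in a fixed compact set and in a set of volume $O(\delta)$. For small $\delta$, the Sobolev inequality and the Lax--Milgram theorem give a solution $\phi_\delta\ge0$ of
\[
c_n(-\Delta+N)\phi_\delta=f_\delta(1+\phi_\delta),\qquad\|\phi_\delta\|_{H^1}\to0 .
\]
Near infinity $e^{-N\rho}-e^{-(N+1)\rho}$ is a supersolution of $-\Delta+N$. Hence $e^{N\rho}|\nabla^k\phi_\delta|\to0$ uniformly there as $\delta\to0$. By \eqref{eq:conformal}, Theorem \ref{thm:PMT} applies to $(1+\phi_\delta)^{4/(n-1)}G_\delta$. It gives $2\mathfrak M+o(1)\ge0$.
\end{proof}

We now remove the singular set. This is where its compactness is used.

\begin{lemma}\label{lem:smooth}
Let $\Omega$ be an $\eta$-minimizing region with $\eta>0$, and let $Q\subset\Omega$ be compact. There is an open set $D$ with $Q\subset D\subset\Omega$, such that $\partial D$ is smooth with $H>0$ and $D=\Omega$ outside $M_{r_0+4}$.
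\end{lemma}

\begin{proof}
Call a smooth function \emph{good} if its Hessian has negative trace on every tangent hyperplane. A regular superlevel set of a good function has $H>0$. A regularized minimum of good functions is good, since its Hessian is at most a convex combination of theirs.

Let $d=\dist(\cdot,\Sigma)$. For small $\delta$ consider the compact shell
\[
T=\{x\in\Omega\cap\overline M_{r_0+3}:\ \delta/2\le d(x)\le2\delta\}.
\]
A point $x'\in\Sigma$ nearest to $x\in T$ is regular, and $H(x')\ge3c$ for some $c>0$ independent of $x$ and $\delta$. Bend $\Sigma$ slightly away from $\Omega$ near $x'$, keeping $x'$ fixed and $H(x')\ge2c$. The distance $d_x$ to the bent hypersurface is smooth near $x$ and touches $d$ from above at $x$. At $x$, the Riccati equation gives $\Delta d_x\le-2c+C\delta\le-c$. Comparison with $\dist(x',\cdot)$ gives $\nabla^2d_x\le C/\delta$.

Let $k_1$ be the least eigenvalue of $\nabla^2d_x$ on $(\nabla d_x)^\perp$. For a unit vector $\xi$ put $\tau=1-\langle\xi,\nabla d_x\rangle^2$. The trace of $\nabla^2d_x-L\,dd_x\otimes dd_x$ on $\xi^\perp$ is at most
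\[
(1-\tau)\Delta d_x+\tau(\Delta d_x-k_1-L)\le-(1-\tau)c+\tau\big((n-1)C/\delta-L\big).
\]
This is negative if $L$ is large, depending on $\delta$. So $f=-e^{-Ld}$ is touched from above at each $x\in T$ by a good function $f_x$.

We approximate $f$ by Richberg's method \cite{Ric}. On a small ball $\mathcal B_{\rho_x}(x)$, the function $f_x+\epsilon_x(\dist(x,\cdot)^2-\rho_x^2/2)$ is good and close to $f$ if $\epsilon_x>0$ is small. It is smaller than $f$ near $x$ and larger than $f$ near the boundary of the ball. Cover $T$ by finitely many of the sets where these functions are smaller than $f$, and take their regularized minimum. We obtain a good function $f_1$ near $T$, as close to $f$ as we wish.

On $T\cap\{r\ge r_0+1\}$ the function $f$ is itself smooth and good, by Corollary \ref{cor:graph}. Let $\beta(r)$ be smooth, equal to $1$ near $r_0+1$ and to $-1$ for $r\ge r_0+2$. For small $\epsilon$ the function $f+\epsilon\beta$ is good there. Choose $|f_1-f|<\epsilon/2$. The regularized minimum of $f_1$ and $f+\epsilon\beta$ is a good function $f_2$ near $T$, which equals $f-\epsilon$ for $r\ge r_0+2$.

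Take a regular value of $f_2$ close to $-e^{-L\delta}$. In $M_{r_0+3}$, let $D$ be the union of the corresponding superlevel set and $\Omega\cap\{d>2\delta\}$. Near $S_{r_0+3}$ it has the form $\Omega\cap\{d>\delta'\}$ with $\delta'<2\delta$. Continue it as $\Omega\cap\{d>\delta'\zeta(r)\}$, where $\zeta$ is a fixed cutoff function that passes from $1$ to $0$ within $(r_0+3,r_0+4)$. For small $\delta$ this part of the boundary is $C^2$ close to $\Sigma$, so it has $H>0$. Also $Q\subset D$.
\end{proof}

\subsection{Positivity of the mass of a minimizing region}

Let $DR_g$ be the linearization of scalar curvature at $g$, and put
\[
\mathbb U(q)=W(\Div q-d\tr q)-q(\nabla W,\cdot)+(\tr q)\,dW ,
\]
computed with respect to $b$. By \eqref{eq:VW}, $\Div\mathbb U(q)=W\,DR_b(q)$. Definition \ref{def:AH} gives $(\Div q)(\partial_r)=-\coth r\,\tr q$. A direct calculation then shows that, uniformly on $S^n$,
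\begin{equation}\label{eq:aspect}
\sinh^nr\;\mathbb U(q)(\partial_r)\to2w\mu,\qquad R_g+nN=DR_b(q)+O(e^{-2Nr})=o(e^{-Nr}).
\end{equation}

The case $\varepsilon=0$ of the next proposition is all that is needed for the inequalities. The general case serves for rigidity.

\begin{proposition}\label{prop:mass}
Every ball $B$ has a connected minimizing region $\Omega$ with the following property. For each weight $W$ there is a function $\hat W>0$ on $\Omega$, with $\Delta_g\hat W=N\hat W$ and $\hat W-W$ bounded near infinity, such that
\begin{equation}\label{eq:mass}
2m(\Omega,W)\ge\varepsilon\int_\Omega\big(DR_g(k)+\varphi\big)\hat W-C\varepsilon^2\qquad\text{for all small }\varepsilon\ge0 .
\end{equation}
Here $k$ is any smooth symmetric $2$-tensor and $\varphi\le R_g+nN$ is any smooth function, both compactly supported in $\Omega$. The constant $C$ and the range of $\varepsilon$ depend on $k$ and $\varphi$. In particular, $m(\Omega,W)\ge0$.
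\end{proposition}

\begin{proof}
\textbf{Step 1: Approximation by regions that are standard at infinity.}

Take $\eta_j\downarrow0$ and $\eta_j$-minimizing regions $\Omega_j$ for $B$ that converge to a minimizing region $\Omega$. Let $u_j$ be their graph functions. The region $\Omega$ is connected, since it has only one unbounded component and a bounded component could be removed. Apply Lemma \ref{lem:smooth} to $\Omega_j$ and keep the unbounded component $D_j'$. We can arrange that each compact subset of $\Omega$ lies in $D_j'$ for large $j$.

Let $\chi:\mathbf R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Take $\lambda=\lambda_j\to\infty$ and put $\chi_j=\chi(r-\lambda)$. In the end, replace $g$ by $g_j=b+\chi_jq$ and $u_j$ by $\chi_ju_j$. Call the resulting domain $D_j$. Outside a compact set, $(D_j,g_j)$ is exactly $(\Pi,b)$. Define
\[
F_j=(R_{g_j}+nN)-\chi_j(R_g+nN),\qquad H_j=H(\partial D_j,g_j)-\chi_jH(\partial D_j',g),
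\]
where the two boundaries are identified as graphs over $P$. Then $R_{g_j}+nN\ge F_j$ and $H(\partial D_j,g_j)\ge H_j$. Both functions are supported in $\{|r-\lambda|\le2\}$. By \eqref{eq:aspect} and \eqref{eq:graph}, on this set
\begin{align*}
F_j&=DR_b(\chi_jq)+o(e^{-N\lambda})=O(e^{-N\lambda}),\\
H_j&=(\Delta_\gamma-n)(\chi_ju_j)+O(e^{-N\lambda})=O(e^{-a\lambda}).
\end{align*}
The set has volume $O(e^{n\lambda})$, and it meets $P$ in area $O(e^{(n-1)\lambda})$. Apply the divergence theorem to $\mathbb U(\chi_jq)$ on $\Pi\cap\{\lambda\le r\le\lambda+1\}$. The term along $P$ is $O(e^{-\lambda})$, so by \eqref{eq:aspect}
\[
\int_{D_j}WF_j=-\int_{S_\lambda\cap\Pi}\mathbb U(q)(\partial_r)+o(1)=-2\int_Bw\mu+o(1).
\]
Green's formula on $P$ and \eqref{eq:flux} give $\int_{\partial D_j}WH_j=-\mathcal F(\Omega_j,W)+o(1)$. The fluxes converge, and therefore
\begin{equation}\label{eq:errors}
\int_{D_j}WF_j+2\int_{\partial D_j}WH_j\longrightarrow-2m(\Omega,W).
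\end{equation}

\textbf{Step 2: A uniform linear estimate.}

We have no control on the curvature of $\partial D_j$ in $M_{r_0+4}$, so we use a barrier which is constant there. Let $\zeta(r)$ be a cutoff function, equal to $0$ for $r\le r_0+6$ and to $1$ for $r\ge r_0+7$. Take $\tau\in C_c^\infty(-1,1)$ with $\tau(0)=0$ and $\tau'(0)=1$. For $r_2\ge r_0+7$, let $\ell(r)$ be smooth and convex, with $\ell=0$ for $r\le r_2$ and $\ell'=1$ for $r\ge r_2+1$. Put
\[
\beta=e^{-\ell(r)/2}\big(1-\epsilon_0\,\zeta\,\tau(s-\chi_ju_j)\big).
\]
Since $\Delta r\ge0$ for large $r$, we have $\Delta e^{-\ell/2}\le\frac14e^{-\ell/2}$. The function $\zeta\tau(s-\chi_ju_j)$ is bounded in $C^2$ and vanishes on $\partial D_j$. On $\partial D_j$ we also have $\partial_\nu r=O(e^{-r})$, because $\partial_s\cosh r$ is constant on $P$. Choose $\epsilon_0$ small and then $r_2$ large. We obtain, uniformly in $j$,
\[
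(-\Delta+N)\beta\ge2\beta,\qquad\partial_\nu\beta\ge0\ \text{ on }\partial D_j,\qquad\partial_\nu\beta\ge\tfrac{\epsilon_0}4\beta\ \text{ on }\partial D_j\cap\{r\ge r_2\}.
\]
Moreover $\beta$ is comparable to $e^{-r/2}$ in the end.

Let $\phi\in H^1(D_j)$ solve $(-\Delta+N)\phi=f_1$ and $\partial_\nu\phi=f_2$, with smooth compactly supported data and $f_2$ supported in $\{r\ge r_2\}$. Near infinity, the even extension of $\phi$ solves $\Delta_b\phi=N\phi$. So it is smooth, and it is $O(e^{-Nr})$ with all derivatives. The maximum principle gives
\begin{equation}\label{eq:linear}
\sup\frac{|\phi|}\beta\le C\Big(\sup\frac{|f_1|}\beta+\sup\frac{|f_2|}\beta\Big),
\end{equation}
with $C$ independent of $j$. The same holds for $g_j+\varepsilon k$ when $\varepsilon$ is small.

Let $\tilde W$ be $W$ times a cutoff function that vanishes for $r\le r_2$ and equals $1$ for $r\ge r_2+1$. Then $(\Delta-N)\tilde W=O(e^{-nr})$ and $\partial_\nu\tilde W=O(e^{(1-a)r})$, and both have compact support. As $a-1>\frac12$, the Lax--Milgram theorem and \eqref{eq:linear} give a function $W_j$ on $(D_j,g_j)$ with
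\[
\Delta W_j=NW_j,\qquad\partial_\nu W_j=0,\qquad|W_j-\tilde W|\le C\beta .
\]
By the maximum principle $W_j>0$. A subsequence converges locally smoothly in $\Omega$ to a function $\hat W$, which is positive by the strong maximum principle. Since $\int|F_j|+\int|H_j|\to0$, the limit \eqref{eq:errors} remains true with $W_j$ in place of $W$.

\textbf{Step 3: Conformal correction.}

Let $Q$ be the union of the supports of $k$ and $\varphi$. Put
\[
G_j=g_j+\varepsilon k,\qquad F=F_j+f_\varepsilon,\qquad f_\varepsilon=R_{g+\varepsilon k}-R_g+\varepsilon\varphi .
\]
For $\varepsilon\le1$ and large $j$ we have $R_{G_j}+nN\ge F$. On $(D_j,G_j)$ solve
\[
c_n(-\Delta+N)\phi+F(1+\phi)=0,\qquad c_n\partial_\nu\phi+2H_j(1+\phi)=0,\qquad\phi\in H^1 .
\]
For small $\varepsilon$ and large $j$ this problem is coercive: $F$ and $H_j$ are uniformly small, and $H_j$ is supported where $\partial D_j$ is a graph with bounded geometry. Applying \eqref{eq:linear} and absorbing the terms $F\phi$ and $H_j\phi$, we get
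\begin{equation}\label{eq:phi}
|\phi|\le C\big(\varepsilon+e^{(\frac12-a)\lambda}\big)\beta .
\end{equation}
In particular $1+\phi>0$. By \eqref{eq:conformal}, the metric $(1+\phi)^{4/(n-1)}G_j$ satisfies the hypotheses of Lemma \ref{lem:double}. Its mass $\mathfrak M_j$ is therefore nonnegative.

We compute $\mathfrak M_j$ by Green's formula for $\phi$ and $W_j$. The function $(\Delta_{G_j}-N)W_j$ is $O(\varepsilon)$ and is supported in $Q$. Hence
\[
0\le\mathfrak M_j=-\int_{D_j}W_jF(1+\phi)-2\int_{\partial D_j}W_jH_j(1+\phi)+O\big(\varepsilon\sup_Q|\phi|\big).
\]
By \eqref{eq:phi},
\[
\int W_j|F_j\phi|+\int W_j|H_j\phi|\le Ce^{(n-a)\lambda}\big(\varepsilon e^{-\lambda/2}+e^{-a\lambda}\big)\longrightarrow0 .
\]
On $Q$ we have $\phi=O(\varepsilon)+o(1)$ and $f_\varepsilon=\varepsilon(DR_g(k)+\varphi)+O(\varepsilon^2)$. Letting $j\to\infty$ and using \eqref{eq:errors} gives \eqref{eq:mass}.
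\end{proof}

\subsection{Monotonicity, positivity and rigidity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The argument has four steps.

\textbf{Step 1: Monotonicity.}

Along a path \eqref{eq:path}, the function $t\mapsto\mathcal S(B_t)$ is locally Lipschitz. Apply \eqref{eq:key} and Proposition \ref{prop:mass} to each ball $B_t$ with the weight $W_t$. They show that the lower right derivative is nonnegative everywhere, so the function is nondecreasing. This proves (1) when $\overline B\subset B'$, and the general case follows by continuity.

\textbf{Step 2: Positivity.}

Let $B'\subset B$ shrink to a point. Then $E(B')\to0$. The half-space $\Pi_{B'}$ eventually lies in the end and is admissible. Hence
\[
A(B')\le\mathcal A(\Pi_{B'})\le C\int_{P_{B'}}e^{-Nr}\longrightarrow0 .
\]
By Step 1, $\mathcal S(B)\ge\liminf\mathcal S(B')\ge0$. This proves (2).

\textbf{Step 3: Equality forces constant curvature.}

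Suppose $\mathcal S(B)=0$. By (1) and (2), $\mathcal S$ vanishes on every ball contained in $B$. Let $\overline{B'}\subset B$, and let $\Omega$ be the region for $B'$ given by Proposition \ref{prop:mass}. Then \eqref{eq:key} shows that $m(\Omega,W)=0$ for every weight $W$ for $B'$.

Divide \eqref{eq:mass} by $\varepsilon$ and let $\varepsilon\to0$. Taking $k=0$ gives $R_g=-nN$ on $\Omega$. Taking $\varphi=0$ and both signs of $k$ gives $DR_g^*\hat W=0$. Since $\Delta\hat W=N\hat W$, this means
\begin{equation}\label{eq:static}
\nabla^2\hat W=\hat W\,T,\qquad T=\Ric+Ng .
\end{equation}
The weights for $B'$ span a space of dimension $n+1$. As $\hat W-W$ is bounded near infinity, \eqref{eq:static} has $n+1$ linearly independent solutions on $\Omega$.

Fix $x\in\Omega$. A solution is determined by its $1$-jet at $x$. So the gradients at $x$ of the solutions that vanish at $x$ contain an $n$-dimensional subspace $\mathcal E\subset T_xM$. Differentiating \eqref{eq:static} gives
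\begin{equation}\label{eq:curv}
R(Y,Z)\xi=\langle Y,\xi\rangle TZ-\langle Z,\xi\rangle TY\qquad\text{for all }\xi\in\mathcal E .
\end{equation}
Pairing with $\xi$ shows that each $\xi\in\mathcal E$ is an eigenvector of $T$. Thus $T$ has a single eigenvalue $t_1$ on $\mathcal E$, and an eigenvalue $t_0$ on the unit normal $\xi_0$ of $\mathcal E$.

By \eqref{eq:curv}, $\Ric(\xi_0,\xi_0)=-nt_0$. So $t_0=N-nt_0$, which gives $t_0=1$. Since $\tr T=N$, also $t_1=1$. Every $2$-plane in $T_xM$ meets $\mathcal E$, so \eqref{eq:curv} shows that all sectional curvatures of $\Omega$ equal $-1$.

\textbf{Step 4: The region is a half-space.}

Consider a radial ray contained in $\Omega$, and write $g=dr^2+g_r$. By the Jacobi equation,
\[
g_r=e^{2r}G_++2G_0+e^{-2r}G_0G_+^{-1}G_0,
\]
where $G_+$ and $G_0$ do not depend on $r$. Since $g_r-\sinh^2r\,g_0\to0$, we get $g_r=\sinh^2r\,g_0$. Hence $g=b$ near each point of $B'$, and $\mu=0$ on $B'$.

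Let $\overline{B''}\subset B'$. We claim that the identity map near infinity extends to an isometric embedding $I:\overline\Pi_{B''}\to\Omega$. Take a path \eqref{eq:path} with $B_0=B''$. The claim holds for $B_t$ when $t$ is very negative. The set of $t\le0$ for which it holds is open, because $\Omega$ has constant curvature and $I$ is the identity outside a compact set.

At a limit value $t$, the map $I$ extends to a proper isometric immersion $\overline\Pi_{B_t}\to\overline\Omega$ which is injective in the interior. If $I(P_{B_t})$ touches $\partial\Omega$, the contact point is regular. By the strong maximum principle the contact set is then open and closed in $P_{B_t}$. If two points of $P_{B_t}$ have the same image, the two totally geodesic sheets are tangent there and so coincide locally. The set of double points is then open and closed as well. Neither set contains points near infinity, so both are empty. This proves the claim.

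The set $I(\Pi_{B''})$ is admissible and has $\mathcal A=0$. On the other hand, $A(B'')=E(B'')-\mathcal S(B'')=0$. By Lemma \ref{lem:least}, $I(\Pi_{B''})$ is a minimizing region for $B''$.

Finally, let $B''$ and $B'$ increase to $B$. The embeddings agree near infinity, hence wherever they are both defined. They give an isometric embedding $I:\Pi_B\to M$. Its image is a limit of minimizing regions that satisfy \eqref{eq:trap} uniformly, so it is a minimizing region for $B$. This proves (3).
\end{proof}

\end{document}
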